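# Semistability at infinity and boundaries of systolic and hierarchically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every systolic group is semistable at infinity, which answers a question of Osajda, and that the boundary of a one-ended systolic group has no cut point. The argument rests on coarse convexity of good geodesics. It also shows that all hierarchically hyperbolic groups and all Helly groups are semistable at infinity. In particular, $H^2(G;\mathbb ZG)$ is free abelian for each of these groups.

## 1. Introduction

A finitely presented group $G$ is *semistable at infinity* if any two proper rays in its Cayley complex that converge to the same end are properly homotopic. Semistability makes the fundamental group at infinity well defined, and it implies that $H^2(G;\mathbb ZG)$ is free abelian [GM]. Whether every finitely presented group is semistable is a long-standing problem, surveyed in [Mih]. For hyperbolic groups, Bestvina and Mess [BM] reduced it to the absence of cut points in the boundary, which was established in [Bow, Lev, Swa]. Semistability is also known for cubulated groups [She] and for CAT(0) groups with isolated flats [HR].

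A *systolic complex* is a simply connected simplicial complex whose vertex links are flag and contain no induced cycles of length 4 or 5. A group is *systolic* if it acts geometrically on such a complex [JS]. Osajda proved semistability under additional assumptions on the links, and asked whether it holds for all one-ended systolic groups [Osa]. We show that it does.

**Theorem A.** *Every systolic group is semistable at infinity.*

The method extends well beyond systolic complexes. A *conical bicombing* on a metric space is a choice of constant speed geodesics $\sigma_{xy}\colon[0,1]\to E$ from $x$ to $y$, with $\sigma_{yx}(t)=\sigma_{xy}(1-t)$ and
$$d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y').$$

**Theorem B.** *Let $G$ act metrically properly and coboundedly on a complete metric space, preserving a conical bicombing. If $G$ has no infinite torsion subgroup, then it is semistable at infinity. In particular, all hierarchically hyperbolic groups and all Helly groups are semistable at infinity.*

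The last two classes act properly and coboundedly on injective spaces [HHP, CCG+], which carry invariant conical bicombings [Lan]. Their finite subgroups have bounded order [Lan], and their finitely generated torsion subgroups are finite [DHS, HO]. CAT(0) groups satisfy the hypotheses as well, by [HIJ+]. We do not know how to remove the torsion hypothesis from Theorem B.

Osajda and Przytycki [OP] used *good geodesics* to construct a boundary $\partial X$ for a systolic complex $X$. Prytuła [Pry] began the study of the dynamics on $\partial X$, motivated by the theorems of Papasoglu and Swenson [PS] on the topology of CAT(0) boundaries. We obtain the systolic counterpart of their cut point theorem.

**Theorem C** (Theorem 5.3)**.** *If a one-ended group acts geometrically on a systolic complex $X$, then $\partial X$ has no cut point.*

Theorem C does not by itself give Theorem A. In the CAT(0) setting, Geoghegan and Swenson [GSw] showed that failure of semistability produces a *weak* cut point, that is, a point lying in every subcontinuum that meets two given open sets. We adapt their construction, and then take three further steps.

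1. The separations given by weak cut points may cross. When they do, we replace the points by their Tits components. In both cases we obtain a nested family of subsets of $\partial X$, called *branches*.
2. We show that branches have infinite stabilisers. Here we follow the strategy of [Bow, Lev, Swa, PS] and pass to an $\mathbb R$-tree.
3. We translate the obstruction to semistability along the axis of an element that stabilises a branch, and reach a contradiction.

**Organisation.** Section 2 introduces the common setting of the three theorems. Section 3 studies separations of the boundary, and Section 4 constructs the $\mathbb R$-tree. Theorem C is proved in Section 5, and Theorems A and B in Section 6.

## 2. Convex systems and their boundaries

Throughout, $G$ acts geometrically on a simply connected, locally finite simplicial complex $X$ with base vertex $p$. We fix a $G$-invariant metric $d$ on $X^{(0)}$ with finite balls $B(o,r)$, and put $|u|=d(p,u)$. We write $X\setminus B(o,r)$ for the subcomplex spanned by the vertices outside the ball.

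Real arguments of sequences are rounded down. The letter $C$ denotes constants independent of the running parameters, and $u_n\approx v_n$ means that $d(u_n,v_n)$ is bounded. We fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$.

### 2.1. Convex systems

A function $\varphi$ is *$D$-convex* if $\varphi((1-\lambda)s+\lambda t)\le(1-\lambda)\varphi(s)+\lambda\varphi(t)+D$ for $\lambda\in[0,1]$.

**Definition 2.1.** A *convex system* is a $G$-invariant family of maps from intervals of $\mathbb Z$ to $X^{(0)}$, called *good geodesics*, satisfying the following for some $D$.

- **(G1)** Any two vertices are joined by a good geodesic. The family is closed under restriction, shift, reversal and pointwise limits. Each member $\alpha$ satisfies $\big|d(\alpha(i),\alpha(j))-|i-j|\big|\le D$.
- **(G2)** For good $\alpha,\beta$ and any vertex $o$, the functions $d(\alpha(t),\beta(t))$ and $d(o,\alpha(t))$ are $D$-convex.
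- **(G3)** Every $h\in G$ of infinite order has an *axis*: a good line $\ell$ at finite Hausdorff distance from $\langle h\rangle p$.

The system is *almost extendable* if there is $C$ such that, for all vertices $o,u$, some good ray from $o$ meets $B(u,C)$.

In (G3), the position of $h^np$ along $\ell$ is additive in $n$ up to bounded error. Hence $h^np\approx\ell(n\tau)$ for some $\tau>0$, once $\ell$ is suitably oriented.

The good geodesics of a systolic complex form an almost extendable convex system. Indeed, applying [OP, Corollary 3.4] twice gives
$$d(\alpha(\lambda),\beta(\lambda))\le(1-\lambda)\,d(\alpha(0),\beta(0))+\lambda\, d(\alpha(1),\beta(1))+C\tag{2.1}$$
for good geodesics reparametrised linearly by $[0,1]$, and this implies (G2). Condition (G3) follows from [Pry, Theorem 6.1], and almost extendability is [Pry, Theorem B].

The next observation is Ruane's [Rua]; compare [Pry, Theorem 4.3].

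**Lemma 2.2.** *Let $S\subset G$ be finite and suppose $su_n\approx u_n$ for all $s\in S$. Then there are $t_n\in C_G(S)$ with $t_np\approx u_n$.*

*Proof.* Choose $g_n$ with $g_np\approx u_n$. The tuples $(g_n^{-1}sg_n)_{s\in S}$ take finitely many values. Let $n'$ be the least index giving the same value as $n$, and put $t_n=g_ng_{n'}^{-1}$. ∎

**Proposition 2.3.** *A group acting as in Theorem B has a convex system.*

The chains used below are due to Basso [Bas]. For axes of consistent bicombings, see [DL].

*Proof.* Let $E$ be the given space. Its ultrapower $E^\omega$ satisfies the same hypotheses. A *chain* is a sequence in $E^\omega$ in which each interior term is the $\sigma$-midpoint of its neighbours. For two chains, one of which may be constant, the function $d(x_i,y_i)$ is convex. In particular a chain is a geodesic with constant step.

Fix two endpoints and a number of steps. The map that replaces each interior term by the midpoint of its neighbours has a contracting power. Hence any $x,y$ are joined by a chain with $\max(1,\lceil d(x,y)\rceil)$ steps, and this chain satisfies $\big|d(x_i,x_j)-|i-j|\big|\le1$.

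Give $G$ the orbit pseudometric, increased by 1 on distinct elements. Fix $A$ such that the orbit is $A$-dense. Call a sequence in $G$ good if, on each finite interval, its image is $A$-close to a chain satisfying the last inequality. Then (G1) and (G2) hold. They imply that a sufficiently large Rips complex $X$ of $G$ is simply connected.

For (G3), let $\tau$ be the stable translation length of $h$. Put $\theta=\tau$ if $\tau>0$, and $\theta=1$ otherwise. Choose an $L$-Lipschitz curve $\gamma_0\colon\mathbb R\to E$ with $\gamma_0(t+\theta)=h\gamma_0(t)$. For a curve $\gamma$ with these two properties, let $m(t)$ be the midpoint of $\gamma(t-1)$ and $\gamma(t+1)$. Replacing $\gamma(t)$ by $\sigma_{m(t)\gamma_0(t)}(\varepsilon)$ is a contraction of the space of such curves. Let $\gamma_\varepsilon$ be its fixed point.

The function $\psi(t)=d(\gamma_0(0),\gamma_\varepsilon(t))$ satisfies
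$$\psi(t)\le(1-\varepsilon)\,\frac{\psi(t-1)+\psi(t+1)}2+\varepsilon L|t|.$$
A simple random walk stopped at rate $\varepsilon$ has expected displacement at most $\varepsilon^{-1/2}$, so iteration gives $\psi(t)\le L(|t|+\varepsilon^{-1/2})$. Hence $\gamma_\varepsilon(t)$ is within $C\sqrt\varepsilon$ of the midpoint of $\gamma_\varepsilon(t\pm1)$.

By the argument of Lemma 2.2, elements of $C_G(h)$ move the points $\gamma_\varepsilon(0)$ into a fixed ball. An ultralimit as $\varepsilon\to0$ now gives a bi-infinite chain of step $\tau/\theta$ at finite Hausdorff distance from an orbit of $h$. That orbit is unbounded, so $\tau>0$ and the step is 1. ∎

### 2.2. The boundary

From now on we fix a convex system. Let $\partial X$ be the set of good rays modulo finite distance, and put $\overline X=X^{(0)}\cup\partial X$. We write $[u,x]$ for any good geodesic from $u$ to $x\in\overline X$, and $x(t)$ for the point of $[p,x]$ at time $t$. Finite geodesics are extended by a constant. By (G2), good geodesics with the same terminal point satisfy
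$$d(\alpha(t),\beta(t))\le d(\alpha(0),\beta(0))+C.\tag{2.2}$$

The good geodesics from $p$ form a compact metrisable space. By (2.2), having the same endpoint is a closed relation on it. Thus the quotient $\overline X$ is compact and metrisable. Its topology does not depend on $p$, so $G$ acts by homeomorphisms. In the systolic case $\partial X$ is the boundary of [OP]; see also [FO]. The following properties are immediate from (G2).

- **(B1)** We have $x_n\to\xi\in\partial X$ if and only if $[p,x_n]$ and $[p,\xi]$ are $C$-close up to times $T_n\to\infty$.
- **(B2)** If vertices $u_n$ converge to $\xi\in\partial X$ and $[p,x_n]$ passes within $o(|u_n|)$ of $u_n$, then $x_n\to\xi$.
- **(B3)** If a sequence of good geodesics or edge paths leaves every ball, then each of its Hausdorff limits is a continuum in $\partial X$.

We assume from now on that $G$ is one-ended, so $\partial X$ is a continuum. We will use *boundary bumping*: every component of a proper closed subset of a continuum meets the frontier of that subset.

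**Lemma 2.4.** *Let $e,c$ be the ends of a good line. If vertices $u_n$ converge to $e$ and $w_n\in\overline X$ converge to $c$, then $d(p,[u_n,w_n])=o(|u_n|)$.*

*Proof.* We may assume that $w_n$ is a vertex. Let $\kappa\colon[-a,b]\to X^{(0)}$ be the concatenation of $[u_n,p]$ and $[p,w_n]$, with $\kappa(0)=p$. It is $C$-close to the given line on $[-T,T]$, where $T=T_n\to\infty$.

The function $d(u_n,\kappa(t))$ equals $a+t+O(1)$ for $t\le0$, and is $C$-convex on $[-T,T]$ and on $[0,b]$. Hence $d(u_n,w_n)\ge a+b-Cb/T$.

Parametrise $\gamma=[u_n,w_n]$ starting at time $-a$, and put $\varphi(t)=d(\kappa(t),\gamma(t))$. Then $\varphi(-a)=0$, and $\varphi\le Cb/T$ at the other end of the common domain. Convexity gives
$$\varphi(-T/2)\le\Big(1-\frac T{2a}\Big)\varphi(0)+C,\qquad \varphi(T/2)\le\varphi(0)+C,$$
$$2\varphi(0)\le\varphi(-T/2)+\varphi(T/2)+C.$$
Therefore $\varphi(0)\le Ca/T$. ∎

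**Corollary 2.5.** *Let $e,c,u_n$ be as above, and let $z\in\partial X$. If the rays $[u_n,z]$ avoid $B(p,\varepsilon|u_n|)$ for some $\varepsilon>0$, then $e$ and $z$ lie in a continuum missing $c$.*

*Proof.* Take a Hausdorff limit of the rays. It misses $c$ by Lemma 2.4. ∎

### 2.3. The Tits distance

For $\xi,\eta\in\partial X$, condition (G2) gives
$$\angle(\xi,\eta):=\lim_{t\to\infty}\frac{d(\xi(t),\eta(t))}t=\sup_t\frac{d(\xi(t),\eta(t))-D}t.$$
This is a $G$-invariant, lower semicontinuous metric. A *Tits path* is an $\angle$-Lipschitz path; it is continuous in $\partial X$. Let $d_T\in[0,\infty]$ be the associated length metric. A *Tits component* is a class of points at finite $d_T$-distance.

Pointwise ultralimits of 1-Lipschitz paths are 1-Lipschitz. Hence closed Tits balls are compact in $\partial X$, and finite distances are realised by *Tits geodesics*.

The next two lemmas are versions of CAT(0) results from [BB] and [PS]. Put $\Pi=22$.

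**Lemma 2.6.** *If $d_T(\xi,\eta)>\Pi$, then there are neighbourhoods of $\xi$ and $\eta$ in $\overline X$ such that all good geodesics between them meet a fixed ball.*

*Proof.* Otherwise there are vertices $x_n\to\xi$ and $y_n\to\eta$ with $r_n=d(p,[x_n,y_n])\to\infty$. From a point of $[x_n,y_n]$ closest to $p$, travel towards $x_n$ for time $4r_n$, or until $x_n$ is reached. In the first case, continue to $x_n(4r_n)$ along a good geodesic, whose length is at most $r_n+C$ by (2.2). Do the same towards $y_n$.

This gives a path $\beta_n$ of length at most $11r_n$ from $[p,x_n]$ to $[p,y_n]$, at distance at least $r_n$ from $p$. Then $\beta(s)=\lim_\omega\beta_n(sr_n)$ joins $\xi$ to $\eta$. By (G2) we have $\angle(\beta(s),\beta(s'))\le2|s-s'|$, so $d_T(\xi,\eta)\le22$. ∎

The *poles* of an infinite order element $h$ are the ends $h^\pm=\lim h^{\pm n}p$ of its axis. We say that $h$ has *rank one* if $d_T(h^-,h^+)=\infty$.

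**Lemma 2.7.**

1. *If $g_np\to\xi$, $g_n^{-1}p\to\eta$ and $d_T(z,\eta)>\Pi$, then $g_nz\to\xi$. In particular, every fixed point $z\ne h^+$ of $h$ satisfies $d_T(z,h^-)\le\Pi$.*
2. *If $h$ has rank one, then $\{h^+\}$ and $\{h^-\}$ are Tits components, and $C_G(h)$ is virtually cyclic.*
3. *If $\partial X$ has infinite Tits diameter, then Tits components are meagre, and every orbit of every finite index subgroup is dense.*

*Proof.* (1) The rays $[g_n^{-1}p,z]$ meet a fixed ball, so $[p,g_nz]$ passes near $g_np$.

(2) Suppose $d_T(z,h^+)<\infty$. The points $h^{-n}z$ stay in a compact Tits ball about $h^+$, so the rays $[h^{-n}p,h^{-n}z]$ meet a fixed ball. Thus $[p,z]$ passes near $h^np$, and $z=h^+$. The same argument applies to $h^-$. For $t\in C_G(h)$, the line $t^{-1}\ell$ joins the poles and so meets a fixed ball. Hence $tp$ is uniformly close to $\ell$.

(3) Since $\partial X$ is connected, finitely many closed Tits balls cannot cover it. By (1), every nonempty open set therefore has infinite Tits diameter. So Tits balls are nowhere dense.

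If $G$ fixed a point of $\partial X$, then its centre would be infinite by Lemma 2.2. Central elements act trivially on $\partial X$, contradicting (1). Thus a nonempty closed invariant set $\Lambda$ contains two points $z\ne z'$.

Let $\xi\in\partial X$ and $g_np\approx\xi(n)$. The rays from $g_np$ to $g_nz$ and to $g_nz'$ diverge linearly. So along a subsequence, one of the two families leaves every ball about $p$. Lemma 2.6 gives $d_T(\xi,\Lambda)\le\Pi$. Hence $\Lambda$ has infinite Tits diameter, and (1) gives $\Lambda=\partial X$. The same proof applies to finite index subgroups. ∎

## 3. Cuts of the boundary

**Definition 3.1.** A *cut* with *centre* $c\in\partial X$ is an equivalence relation $\equiv$ on $\partial X\setminus\{c\}$ such that:

- every continuum missing $c$ lies in one class;
- every $z$ with $d_T(z,c)>\Pi$ is interior to its class.

A cut is *essential* if at least two classes have nonempty interior. For cuts $\equiv,\equiv'$ with centres $c\ne c'$, put
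$$Q(\equiv,\equiv')=\{z\ne c,c'\mid z\not\equiv c'\text{ and }z\not\equiv'c\}.$$
The two cuts *cross* if this set is nonempty.

**Lemma 3.2.** *Let $Q=Q(\equiv,\equiv')$.*

1. *A continuum that meets $Q$ and misses one of $c,c'$ lies in $Q$.*
2. *The set $Q$ is open and misses the Tits components of $c$ and $c'$. Its frontier lies within Tits distance $\Pi$ of $\{c,c'\}$.*
3. *If each centre is interior to its class for the other cut, then $Q=\emptyset$. This holds in particular if $d_T(c,c')=\infty$.*

*Proof.* (1) Suppose the continuum misses $c$. It lies in one $\equiv$-class, so it misses $c'$. Hence it also lies in one $\equiv'$-class.

(2) A Tits path from $Q$, stopped when it first meets $\{c,c'\}$, would contradict (1). The other assertions follow from Definition 3.1.

(3) Choose open neighbourhoods $N\ni c$ and $N'\ni c'$ whose closures lie in the classes in question, and hence miss $Q$. The component of a point of $Q$ in $\partial X\setminus(N\cup N')$ lies in $Q$ by (1). This contradicts boundary bumping. ∎

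The following lemma replaces the splitting of minimal displacement sets in CAT(0) spaces.

**Lemma 3.3.** *Let $h_1,h_2$ have infinite order and fix $c$, where $c\ne h_1^+,h_2^+$. Then $h_1^+$ and $h_2^+$ lie in a continuum missing $c$.*

*Proof.* Suppose first that one of the elements has rank one. By Lemma 2.7, both do, and $h_1^-=c=h_2^-$. Their axes are then asymptotic, so they have a common positive power and $h_1^+=h_2^+$.

Otherwise $d_T(h_1^+,h_2^+)<\infty$. We may assume that every Tits geodesic between these points passes through $c$. Lemma 2.2 gives $t_n\in C_G(h_1,h_2)$ with $t_np\approx c(n)$. Each $t_n$ permutes those Tits geodesics, and therefore fixes $c$. So the rays $t_n^{-1}[p,c]$ subconverge to a good line $\lambda$ ending at $c$. Both $h_i$ have bounded displacement on $\lambda$, so they fix its other end $e$. It suffices to join $e$ to $h^+$ for $h=h_1,h_2$.

Suppose $e=h^-$. For $j\ge0$ the line $h^j\lambda$ joins $e$ to $c$ and passes near $p$, so it is uniformly close to $\lambda$. Then all the points $h^jp$ are close to $\lambda$, and $h^+=c$. This is excluded, so $e\ne h^-$.

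By Lemma 2.2 there are $s_n\in C_G(h)$ with $u_n:=s_np\approx e(n)$. The ray $[u_n,h^+]$ follows the axis $s_n\ell$, so it is uniformly close to $\{h^ju_n\mid j\ge0\}$. Since $e\ne h^-$, there is $\varepsilon>0$ with
$$d(p,h^ju_n)=d(h^{-j}p,u_n)\ge\varepsilon n-C\qquad(j\ge0).$$
Now apply Corollary 2.5. ∎

**Proposition 3.4.** *If the system is almost extendable and has an essential cut, then $\partial X$ has infinite Tits diameter.*

*Proof.* Assume that the diameter is finite, and let $\equiv$ be essential with centre $c$.

*Claim 1. At most one class meets $Gc$.*

Suppose $g_1c\not\equiv g_2c$. Put $\varepsilon=\min_id_T(c,g_ic)$ and $s=\sup_gd_T(c,gc)$. Each $gc\ne c$ is inequivalent to some $g_ic$. Every Tits path between these two points passes through $c$, so $d_T(gc,g_ic)\ge d_T(gc,c)+\varepsilon$. This gives $s\ge s+\varepsilon$, which is absurd.

*Claim 2. The stabiliser $L$ of $c$ has finite index.*

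Choose a class $B$ that misses $Gc$ and has an interior point $\xi$. If $gc\neq c$, then $B\cap gB$ lies in the set $Q$ defined by $\equiv$ and its $g$-translate. This set is empty by Lemma 3.2(2).

Let $g_np\to\xi$, and choose good rays from $p$ passing uniformly close to $g_np$. After passing to a subsequence, their translates by $g_n^{-1}$ converge to a good line. Let $z$ be its forward end. By Lemma 2.4, the ray $[p,g_nz]$ passes within $o(|g_np|)$ of $g_np$. So $g_nz\to\xi$, and $z\in g_n^{-1}B$ for large $n$. Hence the coset $Lg_n$ is eventually constant.

It follows that the elements $g$ with $gp$ in a suitable neighbourhood of $\xi$ lie in finitely many cosets $Lg$, say $N$ of them. This set of elements contains a ball of radius $N$ in a Cayley graph. So the connected Schreier graph of $L$ has a ball of radius $N$ with at most $N$ vertices. This proves the claim.

By Lemma 2.2 there are $t_n$ centralising $L$ with $t_np\approx c(n)$. They act trivially on $\partial X$. The rays $t_n^{-1}[p,c]$ subconverge to a good line from some point $e$ to $c$, and $t_n^{-1}p\to e$ along the subsequence. For $z\ne c$, the ray $t_n^{-1}[p,z]$ ends at $z$, and its distance from $p$ grows linearly in $n$. Corollary 2.5 gives $z\equiv e$. Thus there is only one class, a contradiction. ∎

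## 4. Nested sets and $\mathbb R$-trees

Two subsets $H,H'$ of a set are *nested* if one of $H\cap H'$, $H\setminus H'$, $H'\setminus H$ and the complement of $H\cup H'$ is empty. An element $g$ *skewers* $H$ if $gH\subsetneq H$.

The next proposition is a variant of Levitt's theorem on non-nesting actions [Lev]; see also [DS, Theorem 2.40]. We need to identify the hyperbolic elements, so we give a direct proof modelled on the construction of Haar measure.

**Proposition 4.1.** *Let a finitely generated one-ended group $G$ act transitively on a set $V$ with base point $v$. Let $\mathcal H_0\neq\emptyset$ be an invariant family of pairwise nested, nonempty, proper subsets, closed under complementation. Assume that:*

- *(a) the stabiliser of each member has order at most $N$;*
- *(b) there are finitely many infinite sets such that each member containing $v$ contains one of them;*
- *(c) if $g$ skewers $H\in\mathcal H_0$, then $\bigcap_{n\ge0}g^nH$ is finite.*

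*Then $G$ acts isometrically on an $\mathbb R$-tree, with a hyperbolic element and with arc stabilisers of order at most $N$. Every hyperbolic element skewers a member of $\mathcal H_0$.*

*Proof.* Let $\mathcal H$ be the closure of $\mathcal H_0$ in $2^V\setminus\{\emptyset,V\}$. Its members are pairwise nested, and they are infinite by (b). In particular, the intersection in (c) is empty.

For $x,y\in V$, the set $[x,y]=\{H\mid x\notin H,\ y\in H\}$ is compact, open and totally ordered by inclusion. Let $S$ be a finite symmetric generating set, and put $\mathcal D=\bigcup_{s\in S}[v,sv]$.

*Step 1. Properties of $\mathcal H$.* By nestedness, $g$ skewers $H$ if and only if there is $x$ with
$$g^{-1}x,\ x\notin H,\qquad gx,\ g^2x\in H.\tag{4.1}$$
If $H\in\mathcal H$ satisfies (4.1), then so does some $H'\in\mathcal H_0$, and $gH\subset H'$ by nestedness. Hence $\bigcap g^nH=\emptyset$. Passing to complements gives $\bigcup g^{-n}H=V$.

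Suppose $gH=H$ and $H_n\to H$ with $H_n\in\mathcal H_0$. For large $n$, the sets $H,H_n,gH_n$ are comparable. If $g^{\pm1}$ skewered $H_n$, then $H$ would be $\emptyset$ or $V$. So $gH_n=H_n$, and (a) holds for all of $\mathcal H$.

For $H\in\mathcal H$, the set $\{g\mid gv\in H\}$ is infinite with infinite complement. Since $G$ is one-ended, infinitely many edges of the Cayley graph enter it. Thus $H$ has infinitely many translates in $\mathcal D$. Two of them are comparable, so some element skewers $H$.

*Step 2. Counting.* A *copy* of a subset of $\mathcal H$ is its image under an element of $G$, possibly followed by complementation. By compactness of $\mathcal D$, there is a minimal nonempty closed set $\mathcal L\subset\mathcal H$ equal to all its copies. From now on we work inside $\mathcal L$. By minimality, the copies of any nonempty open set cover $\mathcal L$.

A *segment* is a compact totally ordered subset that contains every element lying between two of its members. No copy of a segment $I$ is properly contained in $I$. Indeed, after squaring we would have $gI\subsetneq I$. Then $g$ would skewer either the largest member of $I$ or the complement of the smallest. All iterates of that set would contain a fixed nonempty set, contrary to Step 1.

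For segments $I,J$, let $(J:I)$ be the largest number of disjoint copies of $I$ in $J$. Thus $(I:I)=1$. Since disjoint subsegments of a segment are linearly ordered, we have
$$0\le(J:I)-(J_1:I)-(J_2:I)\le1\quad\text{if }J=J_1\sqcup J_2,\tag{4.2}$$
$$(J:I)\le k\big((J':I)+2\big)\quad\text{if $k$ copies of $J'$ cover $J$.}\tag{4.3}$$
In particular, $(J:I)$ is finite when $I$ has nonempty interior.

Fix $H_0\in\mathcal L$ and finite sets $F_n$ exhausting $V$. The sets $I_n=\{H\mid H\cap F_n=H_0\cap F_n\}$ are, for large $n$, open segments shrinking to $H_0$. By Step 1, the numbers $N_n=\sum_{s\in S}([v,sv]:I_n)$ tend to infinity. Put
$$\mu(J)=\lim\nolimits_\omega(J:I_n)/N_n.$$
This function takes the same value on all copies of $J$, and it is additive by (4.2). By (4.3) it is finite, and it is positive on nonempty open segments.

*Step 3. The tree.* Put $\delta(x,y)=\mu([x,y])$. This is an invariant pseudometric on $V$, with Gromov products
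$$(x|y)_w=\mu([w,x]\cap[w,y]).$$
The sets $[w,z]\cap[w,x]$ and $[w,z]\cap[w,y]$ are upward closed in $[w,z]$, so one contains the other. Thus $\delta$ is $0$-hyperbolic, and $V$ spans an $\mathbb R$-tree $T$.

Fix $g$ and $x$, and let $I$ be the open segment defined by (4.1). If $I\ne\emptyset$, then $I,gI,\dots,g^{n-1}I$ are disjoint subsets of $[x,g^nx]$, so $g$ is hyperbolic. If $I=\emptyset$, then $[x,gx]$ is covered by two segments of measure $(x|g^2x)_{gx}$. This gives $\delta(x,g^2x)\le\delta(x,gx)$, so $g$ is elliptic. Hence the hyperbolic elements are exactly those that skewer a member of $\mathcal L$. By Step 1 they exist, and each skewers a member of $\mathcal H_0$.

Finally, let a finite set $F\subset G$ fix a nondegenerate arc $\alpha$, lying between the images of $x,y\in V$. For $g\in F$, the members of $[x,y]$ that contain $gx$ form an upward closed set of measure at most $\delta(x,\alpha)$. Those that miss $gy$ form a downward closed set of measure at most $\delta(y,\alpha)$. So some $H\in[x,y]$ belongs to $[gx,gy]$ for every $g\in F$. Then $H$ and $gH$ are comparable. Since $g$ is elliptic, they are equal. Therefore $|F|\le N$. ∎

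We use the following consequence of Guirardel's version of the Rips–Sela structure theorem.

**Theorem 4.2.** *Let a finitely generated one-ended group $G$ act on an $\mathbb R$-tree, with a hyperbolic element and with finite arc stabilisers of bounded order. Then there is a hyperbolic element $g$ such that either $g$ lies in a subgroup $\mathbb Z^2$, or $G$ splits over a two-ended subgroup containing $g$.*

*Proof.* Apply [Gui, Main Theorem] to the minimal subtree. As $G$ does not split over a finite group, this subtree is a graph of actions whose vertex actions are simplicial, axial or of Seifert type. Take a nondegenerate vertex action. Its kernel is finite.

A simplicial vertex action would give a splitting over an arc stabiliser, which is impossible. An axial vertex group has finitely generated image acting on a line with dense orbits, so it contains a subgroup $\mathbb Z^2$ of translations.

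A vertex action of Seifert type is dual to an arational measured foliation on a compact 2-orbifold. An essential simple closed curve, or an essential arc between mirrors, splits the vertex group over a two-ended subgroup. Point stabilisers are elliptic in this splitting, so it extends to $G$. By arationality, the edge group contains a hyperbolic element. ∎

## 5. Branches and cut points

Let $\mathcal C$ be a $G$-invariant family of cuts, and let $P$ be a single point or a Tits component. Two points of $\partial X\setminus P$ lie in the same *branch* at $P$ if they are equivalent for every cut of $\mathcal C$ centred in $P$. Each translate $P'\ne P$ lies in one branch at $P$, which we denote by $[P']_P$.

**Proposition 5.1.** *Suppose that $\partial X$ has infinite Tits diameter and that $P$ has infinitely many translates. Suppose also that some essential cut of $\mathcal C$ has its centre $c$ in $P$, and that cuts of $\mathcal C$ centred in distinct translates of $P$ do not cross. Then:*

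1. *every nonempty open set meets infinitely many translates of $P$;*
2. *every branch $R=[P']_P$ has nonempty interior, and its stabiliser preserves $P$ and is infinite.*

*Proof.* Assertion (1) follows from Lemma 2.7(3) if $P$ is a point, and from Lemma 2.7(1) if $P$ is a Tits component.

The absence of crossings means that, for distinct translates $P_1,P_2$,
$$\partial X=[P_2]_{P_1}\cup[P_1]_{P_2}.\tag{5.1}$$
Hence all branches at translates of $P$ are pairwise nested. An essential cut centred in $P'$ separates two nonempty open sets. One of them misses $[P]_{P'}$, and so lies in $R$. Thus $R$ has nonempty interior.

*Claim 1. Suppose $gR\subset R$ and $gP\ne P$. Then $gP\subset R$ and $g$ has rank one. Moreover, $g^+$ is interior to $R$, $g^-$ is interior to its complement, and some cut separates $g^+$ from $g^-$.*

If $gP\not\subset R$, then (5.1) gives $gR\subset R\subset[P]_{gP}$. Hence $gR=[P]_{gP}\supset P$, contradicting $P\cap R=\emptyset$. So $gP\subset R$. It follows that $g^nP\subset R$ for $n>0$, and $g^nP\cap R=\emptyset$ for $n\le0$. In particular $g$ has infinite order.

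If $P$ is a Tits component, then $d_T(c,gc)=\infty$. If $P=\{c\}$, then every Tits path from $c$ to $g^nc$ passes through $gc$, so $d_T(c,g^nc)=n\,d_T(c,gc)$. In both cases the orbit of $c$ is Tits unbounded. Thus $d_T(c,g^\pm)=\infty$, and $g^{\pm n}c\to g^\pm$.

Every cut centred in $P$ is therefore locally constant at $g^\pm$, and so $g^+\in R$. By (5.1), all $g^{-n}P$ with $n>0$ lie in $[g^{-1}P]_P$, and hence so does $g^-$. Some cut centred in $P$ separates this branch from $R$. It separates the poles, and shows that $g^-$ is interior to the complement of $R$. Its translate by $g$ separates a neighbourhood of $g^+$ from $P$, and this neighbourhood lies in $R$ by (5.1). Finally, a Tits path between the poles would meet $P$, so $g$ has rank one. This proves the claim.

In particular, $gR=R$ implies $gP=P$.

*Claim 2. The group $G$ does not split over a two-ended subgroup containing an element $g$ as in Claim 1.*

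Suppose it does. Then some neighbourhood $Y$ of $\langle g\rangle p$ has two complementary components $U_1,U_2$, neither of which lies within bounded distance of $Y$. Since $G$ is one-ended, their frontiers are unbounded. After passing to a power, we may therefore assume that $g$ preserves both.

For $z\ne g^\pm$, all vertices sufficiently close to $z$ lie in one component of $X\setminus Y$, by (B1). So $U_1,U_2$ determine disjoint $g$-invariant clopen subsets $Z_1,Z_2$ of $\partial X\setminus\{g^\pm\}$. These are nonempty, since $Z_i$ contains any limit of vertices $w_n\in U_i$ with $d(w_n,\langle g\rangle p)=|w_n|\to\infty$.

By boundary bumping, some continuum $K\subset Z_i\cup\{g^\pm\}$ joins a point of $Z_i$ to a pole, say $g^+$. The closure of $\bigcup_{n\ge0}g^{-n}K$ is a continuum in $Z_i\cup\{g^\pm\}$ containing both poles. For one value of $i$, it misses the centre of the cut from Claim 1. This contradiction proves the claim.

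Now assume that $R$ has finite stabiliser. Put $V=Gc$, which is dense in $\partial X$. Let $\mathcal H_0$ consist of the translates of $R\cap V$ and their complements in $V$. We check the hypotheses of Proposition 4.1.

Suppose $g(R\cap V)\subset R\cap V$. Then $R$ and $gR$ meet and both miss $c$, so they are comparable. By Claim 1, a proper inclusion between them remains proper after intersecting with $V$. This gives (a). It also shows that every skewering element is, up to conjugation and inversion, as in Claim 1. For such $g$, Lemma 2.7 gives $\bigcap g^nR\subset\{g^+\}$ and $\bigcap g^{-n}(\partial X\setminus R)\subset\{g^-\}$. This gives (c).

For (b), use (1) and the essential cut to find two distinct branches $R_1,R_2$ at $P$ that contain translates of $P$. Both have infinite intersection with $V$. By (5.1), each translate of $R$ or of its complement that contains $c$ also contains $R_1$ or $R_2$.

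Proposition 4.1 and Theorem 4.2 now give a skewering element that contradicts either Lemma 2.7(2) or Claim 2. ∎

**Lemma 5.2.** *Let $X$ be systolic. An infinite subgroup $H\le G$ that fixes a point of $\partial X$ contains an element of infinite order.*

*Proof.* Finite subgroups of $G$ have bounded order [Prz], so we may assume that $H$ is finitely generated. By Lemma 2.2, its centraliser is infinite. The group $G$ is biautomatic [JS], and hence so is this centraliser [GSh]. An infinite automatic group contains an element $t$ of infinite order [ECH+, Example 2.5.12]. Now $H\le C_G(t)$, and $C_G(t)$ is commensurable with $F_n\times\mathbb Z$ for some $n\ge0$ [OPr, Corollary 5.8]. So $H$ is virtually torsion-free. ∎

**Theorem 5.3.** *If $X$ is systolic and $G$ is one-ended, then $\partial X$ has no cut point.*

*Proof.* Let $\mathcal C$ consist of all partitions of the complement of a point into two nonempty open sets. These are essential cuts, and no two cross, by Lemma 3.2(3). Suppose one of them has centre $c$. By Proposition 3.4 and Lemma 2.7(3), Proposition 5.1 applies to $P=\{c\}$.

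We obtain branches $R_1,R_2$ on opposite sides of this cut, each with nonempty interior and infinite stabiliser. By Lemma 5.2, some infinite order element $h_i$ preserves $R_i$ and fixes $c$.

The set $R_i$ is closed in $\partial X\setminus\{c\}$, and it contains a point outside the Tits components of $h_i^\pm$. By Lemma 2.7(1), it contains a pole of $h_i$. After inverting $h_i$ if necessary, this contradicts Lemma 3.3. ∎

## 6. Semistability at infinity

This section proves the following result, from which Theorems A and B will follow.

**Theorem 6.1.** *Let $G$ be a one-ended group with a convex system. Suppose that $G$ has no infinite torsion subgroup, or that the system consists of the good geodesics of a systolic complex. Then $G$ is semistable at infinity.*

### 6.1. Limit cuts

We turn good geodesics into edge paths by inserting paths of bounded length. Loops of bounded length in $X$ bound discs of bounded diameter. So two paths that fellow travel are homotopic within a bounded neighbourhood, once their endpoints are connected by short paths.

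Fix $m\ge0$. Let $o,u$ be vertices, let $r\ge m$, and let $x,y\in\partial X$. Consider the path that runs from time $T$ on $[u,x]$ back to $u$, and then out to time $T$ on $[u,y]$. We say that $x,y$ are *joined at $u$ modulo $(o,r)$* if, for some choice of rays and all large $T$, this path lies in $X\setminus B(o,m)$ and is homotopic there, relative to its endpoints, to a path in $X\setminus B(o,r)$.

For every $\kappa$ there is $\delta$ such that the following hold for points whose rays from $u$ avoid $B(o,\delta)$.

- **(J1)** Being joined is an equivalence relation. It does not depend on the rays, and it is unchanged if $u$ is moved by at most $\kappa$.
- **(J2)** Two points are joined if their rays are $\kappa$-close up to some time, and avoid $B(o,r+\delta)$ from that time on.

Consider a sequence $(o_k,r_k)$ with
$$c=\lim\nolimits_\omega o_k\in\partial X,\qquad \lim\nolimits_\omega(r_k-|o_k|)<\infty.\tag{6.1}$$
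For $x,y\ne c$, write $x\equiv y$ if they are joined at $p$ modulo $(o_k,r_k)$ for $\omega$-almost all $k$. We call this relation a *limit cut*. Its *horofunction* is $b(w)=\lim_\omega(d(o_k,w)-|o_k|)$, and it satisfies $b(c(t))=-t+O(1)$.

**Lemma 6.2.** *Limit cuts form a $G$-invariant family of cuts. If $b$ is unbounded above on $[p,z]$, then $z$ has a neighbourhood all of whose points are joined to $z$, for $\omega$-almost all $k$.*

*Proof.* For the second assertion, choose $T$ with $b(z(T))$ very large. For $z'$ near $z$, the rays from $p$ to $z$ and $z'$ are $C$-close up to time $T$. By (G2), for $t\ge T$ we have
$$d(o_k,z'(T))\le\max\{|o_k|,d(o_k,z'(t))\}+D.$$
So for almost all $k$, all these rays avoid $B(o_k,r_k+\delta)$ after time $T$, and (J2) applies.

If $d_T(z,c)>\Pi$, then Lemma 2.6 gives $b(z(t))\ge t-C$. Hence $z$ is interior to its class.

Let $K\subset\partial X\setminus\{c\}$ be compact. For any $\delta$ and almost all $k$, all rays from $p$ to $K$ avoid $B(o_k,\delta)$. By (J1), the relation $\equiv$ is an equivalence relation independent of the base point, which gives $G$-invariance. For fixed $k$, the classes of joined points are open in $K$, by (J2). If $K$ is connected, it therefore lies in one class. ∎

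The next proof combines the coning argument of [Pry, Section 3] with the argument of [GSw, Section 5].

**Lemma 6.3.** *If $G$ is not semistable, then the system is almost extendable and, for some $m$, there is an essential limit cut.*

*Proof.* Take base points along a good ray from $p$. By [Geo, Section 16.1], there is $m$ such that the images of $\pi_1(X\setminus B(p,r))$ in $\pi_1(X\setminus B(p,m))$ do not stabilise. So for arbitrarily large $r$, there is a loop $\gamma$ outside $B(p,r)$ whose class does not come from $X\setminus B(p,r+1)$.

Let $u$ be any vertex. If all good geodesics from $u$ to the vertices of $\gamma$ stayed far from $B(p,m)$, they would contract $\gamma$ in $X\setminus B(p,m)$. Letting $r\to\infty$, we obtain a good ray from $u$ through a ball about $p$ of uniform radius. By cocompactness, the system is almost extendable.

For each vertex $u_i$ of $\gamma$, choose a ray from $p$ passing near $u_i$, and let $x_i$ be its endpoint. At the base point use the base ray. If $x_i$ and $x_{i+1}$ were always joined at $u_i$ modulo $(p,r+1)$, then these homotopies would together push $\gamma$ out of $B(p,r+1)$. So some consecutive pair is not joined.

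Translate the corresponding vertex $u_i$ near $p$, and let $r\to\infty$. We obtain a sequence $(o_k,r_k)$ satisfying (6.1), and points $x_k,y_k$ that are not joined at $p$ modulo $(o_k,r_k)$. The rays $[o_k,x_k]$ and $[o_k,y_k]$ meet a fixed ball about $p$.

Put $x=\lim_\omega x_k$ and $y=\lim_\omega y_k$. Both $b(x(t))$ and $b(y(t))$ are at least $t-C$. By Lemma 6.2, the points $x,y$ are interior to their classes, and they are joined to $x_k,y_k$ respectively for almost all $k$. Hence $x\not\equiv y$. ∎

### 6.2. Moving a cut along an axis

**Lemma 6.4.** *Let $\equiv$ be a limit cut with centre $c$, and let $h$ have infinite order. After possibly replacing $h$ by $h^{-1}$, we have $h^+\ne c$ and the following holds.*

*Let $x$ lie outside the Tits components of $h^\pm$ and of all the points $h^nc$. If $x\not\equiv h^+$, then there is a limit cut $\sim$ with $x\not\sim h^+$ and $hx\sim h^+$, such that either*

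- *(i) $\sim$ is a translate of $\equiv$ by a power of $h$; or*
- *(ii) its centre is within Tits distance $\Pi$ of $h^-$, and $h^{-1}x\not\sim h^+$.*

*Proof.* By (G2) and (G3), the functions $n\mapsto d(o_k,h^np)$ are $C$-convex. After possibly inverting $h$, for almost all $k$ we therefore have
$$d(o_k,h^jp)\ge d(o_k,h^np)-C\qquad(j\ge n\ge0).\tag{6.2}$$
So for any integers $n_k\ge0$, the sequence $(h^{-n_k}o_k,r_k)$ satisfies (6.1) and defines a limit cut. Its horofunction is bounded below on $[p,h^+]$, so its centre is not $h^+$.

If $n_k$ is $\omega$-bounded, this cut is a translate of $\equiv$. Otherwise (6.2) implies that $d(h^{n_k}p,[p,o_k])\to\infty$ along $\omega$. Translating by $h^{-n_k}$ and applying Lemma 2.6, we see that the centre is within $\Pi$ of $h^-$.

Fix $k$. For large $n$, the rays $[p,x]$ and $[p,h^+]$ are far from $B(h^{-n}o_k,r_k)$, so $x$ and $h^+$ are joined modulo $(h^{-n}o_k,r_k)$. For almost all $k$ they are not joined when $n=0$. Let $n_k+1$ be the first value of $n$ at which they are joined. The cut defined by $(h^{-n_k}o_k,r_k)$ has the required properties. ∎

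**Lemma 6.5.** *Let $\equiv$ be a limit cut with centre $c$, and let an infinite order element $h$ fix $z\ne c$. Then $z$ is equivalent to a pole of $h$ other than $c$.*

*Proof.* We may assume $z\ne h^\pm$. If $c=h^{\mp}$, apply Corollary 2.5 to the rays $h^{\pm n}[p,z]$. So assume that $c$ is not a pole.

The maps $F^\pm(i,t)=h^{\pm i}z(t)$, for $i,t\ge0$, extend to proper maps of a quadrant into $X$, in which unit squares have uniformly bounded images. If $\lim_\omega d(o_k,F^+)=\infty$, then a homotopy across this quadrant shows that $z\equiv h^+$. The same applies to $F^-$.

In the remaining case, $o_k\approx h^{i_k}z(t_k)\approx h^{-j_k}z(t'_k)$ along a subsequence. Here $i_k,j_k\to\infty$, because $c\ne z$. By Lemma 2.2, every point of $[p,z]$ is uniformly close to an axis $s\ell$ with $s\in C_G(h)$. So $[p,z]$ contains longer and longer segments that follow such axes.

Let $v_k$ be the midpoints of these segments, and choose $s_k\in C_G(h)$ with $s_kp\approx v_k$. Then $s_k^{-1}p$ subconverges to a pole, say $h^-$. By Lemma 2.4, the ray $[s_k^{-1}p,h^+]$ passes within $o(|v_k|)$ of $p$. Thus $[p,h^+]$ passes within $o(|v_k|)$ of $v_k$. This gives $z=h^+$, a contradiction. ∎

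### 6.3. A fixed point lemma for systolic complexes

The next lemma removes the torsion hypothesis in the systolic case. Its last step is the normal structure argument of Kirk [Kir].

**Lemma 6.6.** *Let $X$ be systolic. Let $\equiv,\equiv'$ be limit cuts with centres $c\ne c'$ in a Tits component $\Theta$. Let $R\subset Q(\equiv,\equiv')$ lie in one class of each cut. If $H\le G$ and $Hc\subset\overline R\cap\Theta$, then $H$ fixes a point of $\partial X$.*

*Proof.* Let $b,b'$ be the two horofunctions.

*Claim. For every $\xi\in\overline R\cap\Theta$, the function $b$ is bounded above on $[p,\xi]$.*

Suppose not. By Lemma 6.2, $\xi$ lies in the $\equiv$-class of $R$, so $\xi\not\equiv c'$. Since $\xi\notin Q(\equiv,\equiv')$, it is not in the $\equiv'$-class of $R$. By Lemma 6.2 again, $b'$ is bounded above on $[p,\xi]$.

Let $\alpha_T\colon[0,1]\to X^{(0)}$ be a good geodesic from $c'(T)$ to $\xi(T)$. By (2.1),
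$$b'(\alpha_T(\lambda))\le-(1-\lambda)T+C,\qquad d(\alpha_T(\lambda),\xi(\lambda T))\le(1-\lambda)T+C.$$
In particular $|\alpha_T(\lambda)|\ge T/3-C$. A Hausdorff limit of these geodesics is a continuum containing $c'$ and $\xi$, so it contains $c$.

Along a subsequence we thus have $w_T=\alpha_T(\lambda_T)\to c$, with $\lambda_T\to\lambda$ and $|w_T|/T\to\nu\ge1-\lambda$. Here $\lambda>0$, because $c\ne c'$. Applying (2.1) to $[p,w_T]$ and $[p,\xi(\lambda_TT)]$ gives $d(c(\nu t),\xi(\lambda t))\le(1-\lambda)t+C$. Hence
$$b(\xi(\lambda t))\le-\nu t+(1-\lambda)t+C\le C.$$
This contradiction proves the claim.

Let $\mathcal K$ be the compact cone of pairs $v=(s,\xi)\in[0,1]\times\partial X$, with all points $(0,\xi)$ identified, and put $v(t)=\xi(st)$. Consider the functions
$$f(v)=\lim_{t\to\infty}f_t(v(t))/t,$$
where either $f_t(u)=b(g^{-1}u)-b(g^{-1}p)$ for some $g\in H$, or $f_t(u)=d(w(t),u)$ for some $w\in\mathcal K$. We call the first kind *slopes*. The second kind defines a $G$-invariant metric on $\mathcal K$. By (2.1), we have $f(v)=\sup_t(f_t(v(t))-C)/t$, so each $f$ is lower semicontinuous.

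Suppose $u_t$ are vertices with $|u_t|\le t+C$. Reparametrise $[p,u_t]$ by $[0,t]$ and take a limit. By (2.1), this gives $v\in\mathcal K$ with $f(v)\le\limsup f_t(u_t)/t$ for all $f$. With $N=\dim X+1$, we draw two consequences.

*Averages.* For $v_1,\dots,v_N\in\mathcal K$, there is $v$ with $f(v)\le\frac1N\sum_jf(v_j)$ for all $f$. To obtain $u_t$, start at $v_1(t)$ and, for $j=2,\dots,N$, move a fraction $1/j$ of the way to $v_j(t)$ along a good geodesic.

*Helly property.* A family of sublevel sets of the functions $f$ has a common point whenever any $N$ of them do. By compactness it suffices to treat finite families. Balls in $X$ are convex [JS], and hence so are the sublevel sets of each $f_t$. A finite family of convex vertex sets in $X$ has a common vertex whenever any $N$ of them do [BC]. Apply this to $B(p,t)$ and the sets $\{f_t\le at+C\}$ corresponding to the given sets $\{f\le a\}$.

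Let $K_0$ be the set on which all slopes are at most $-1/N$. The slope associated with $g$ equals $-1$ at $(1,gc)$. By the claim, it is nonpositive at $(1,g'c)$ for all $g'\in H$. The two properties therefore show that $K_0\ne\emptyset$.

Choose a minimal nonempty $H$-invariant intersection of sublevel sets $K\subset K_0$, and let $\Delta$ be its diameter. By the same two properties, some point of $K$ is within $(1-1/N)\Delta$ of all points of $K$. The set of such points is again an invariant intersection of sublevel sets, so it equals $K$. Thus $\Delta=0$. The single point of $K$ is not the apex, and it gives the required fixed point. ∎

### 6.4. Proofs of the main theorems

*Proof of Theorem 6.1.* Suppose that $G$ is not semistable. By Lemma 6.3 there is an essential limit cut, and by Proposition 3.4 the Tits diameter is infinite. Let $\Theta$ be the Tits component of its centre, and let $\mathcal C$ be the family of all limit cuts.

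**Case 1: two limit cuts $\equiv,\equiv'$ with centres $c,c'\in\Theta$ cross.**

Put $Q=Q(\equiv,\equiv')$. This nonempty open set misses $\Theta$, so $\Theta$ has infinitely many translates by Lemma 2.7(3). By Lemma 3.2(3), Proposition 5.1 applies to $P=\Theta$. The set $Q$ is a union of branches, so it contains a branch $R$ whose stabiliser $H$ is infinite and preserves $\Theta$.

Fix $x\in R$, and let $N$ be a small open neighbourhood of $c$. The component of $x$ in $\partial X\setminus N$ lies in $Q$ by Lemma 3.2(1). It therefore misses $\Theta$ and lies in $R$. Boundary bumping gives $c\in\overline R$, and so $Hc\subset\overline R\cap\Theta$. In particular $Hc$ lies in the frontier of $Q$, which is a compact subset of $\Theta$.

The group $H$ contains an element $h$ of infinite order, either by hypothesis or by Lemmas 6.6 and 5.2. Both its poles lie in $\Theta$. Indeed, if $h^-\notin\Theta$, then $h^+=\lim h^nc\in\Theta$. So $h$ has rank one and $\Theta=\{h^+\}$, contradicting $c\ne c'$. The argument for $h^+$ is symmetric.

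Apply Lemma 6.4 to $\equiv$ and to $\equiv'$. Any resulting cut $\sim$ would be centred in $\Theta$ and would separate $x$ from $hx$. This is impossible, since both points lie in $R$. Hence, for each of the two cuts, $x$ is equivalent to a pole. The poles are not in $Q$, so after possibly inverting $h$ we have
$$x\equiv h^+,\qquad x\equiv'h^-.$$
Since $x\not\equiv'c$, we have $h^-\ne c$. Since $h^-\notin Q$, we have $h^-\not\equiv h^+$. Thus every Tits geodesic between the poles passes through $c$, and so $h$ fixes $c$. This contradicts Lemma 3.3 applied to $h$ and $h^{-1}$.

**Case 2: no two limit cuts centred in $\Theta$ cross.**

Let $\equiv$ be the essential cut and $c$ its centre. By invariance and Lemma 3.2(3), Proposition 5.1 applies to $P=\{c\}$. We obtain branches $R_1,R_2$ in different $\equiv$-classes, each with nonempty interior and infinite stabiliser. By hypothesis or by Lemma 5.2, some infinite order element $h_i$ preserves $R_i$ and fixes $c$. In view of Lemma 3.3, the following claim gives a contradiction.

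*Claim. The $\equiv$-class of $R_i$ contains a pole of $h_i$.*

Write $h=h_i$, oriented as in Lemma 6.4. By Lemma 2.7(3), there is $x\in R_i$ outside the Tits components of $c$ and $h^\pm$. We may assume $x\not\equiv h^+$. Let $\sim$ be the cut given by Lemma 6.4, and let $z$ be its centre.

This cut separates $x$ from $hx$, which lie in the same branch at $c$. So $z\ne c$, and alternative (ii) holds. By Lemma 2.7(1), we have $d_T(c,h^-)\le\Pi$. Thus $h^-$ and $z$ lie in $\Theta$. As $\Theta$ has more than one point, $h$ does not have rank one, and $h^+\in\Theta$.

Both $\sim$ and its translate by $h$ separate $x$ from $h^+$. Suppose $hz\ne z$. Since these cuts do not cross, for one of them $x$ is equivalent to the centre of the other. So one of $z,hz$ lies on every Tits path from the other to $h^+$. This is impossible, because $d_T(z,h^+)=d_T(hz,h^+)<\infty$. Hence $hz=z$.

One of $x,hx$ is not $\sim$-equivalent to $c$. Since $\equiv$ and $\sim$ do not cross, that point is $\equiv$-equivalent to $z$. By Lemma 6.5, it is $\equiv$-equivalent to a pole of $h$. This proves the claim and the theorem. ∎

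*Proof of Theorems A and B.* For one-ended groups, apply Theorem 6.1, using Proposition 2.3 in the case of Theorem B.

In general, $G$ is the fundamental group of a finite graph of groups with finite edge groups and with finitely presented vertex groups that are finite or one-ended [Dun]. Such a group is semistable if its vertex groups are [MT].

For Theorem A, the vertex groups are systolic, because finitely presented subgroups of systolic groups are systolic [HMP].

For Theorem B, let $G_v$ be a vertex group. A path with endpoints in $G_vp$ can leave a fixed neighbourhood of this orbit only through a uniformly bounded set corresponding to an incident edge, and it must return through the same set. So good geodesics with endpoints in $G_vp$ stay uniformly close to $G_vp$. Moving their vertices to this orbit gives a convex system for $G_v$, and Theorem 6.1 applies. ∎
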